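\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\U}{\operatorname{U}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\fu}{\mathfrak{u}}
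\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Simply connected symplectic Fano manifolds]{Orbifold fibrations and simply connected symplectic Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

A closed symplectic manifold $(M,\omega)$ is called {\it monotone}, or
symplectic Fano, if $c_1(M)$ is a positive multiple of $[\omega]$ in real
cohomology. When $\omega$ is K\"ahler, $M$ is a complex Fano manifold, and
its topology is severely restricted. It is simply connected, and in each
dimension there are only finitely many deformation types (\cite{KMM}). It
is a basic problem to decide how much of this survives without a complex
structure. In dimension 4 every monotone manifold is diffeomorphic to a
complex Fano surface (\cite{OO}). Fine and Panov \cite{FP3} conjectured
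the analogous statement in dimension 6 in the presence of a circle
action, and under this assumption simple connectivity was proved in
\cite{LP}.

Monotone manifolds which are not K\"ahler are scarce. The basic examples
are the twistor spaces of closed hyperbolic manifolds of even dimension
at least 6, with the symplectic form found by Reznikov \cite{Re}. Fine
and Panov \cite{FP1} showed that they are monotone. They start in
dimension 12, and what prevents them from being K\"ahler is the infinite
fundamental group they inherit from the base. This leaves the question
whether a {\it simply connected} monotone manifold must be diffeomorphic
to a complex Fano manifold, or at least whether there are only finitely
many of them in each dimension. Simply connected symplectic manifolds
which are not K\"ahler go back to McDuff \cite{Mc1}, but we know of no
earlier monotone example.

The twistor fibrations are associated to fat bundles in the sense of
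Weinstein \cite{We}. In their work on Eschenburg spaces, Florit and
Ziller \cite{FZ} pointed out that one gains many more such fibrations by
allowing the base to be an orbifold, even when the goal is a manifold,
and they used arithmetic conditions to make its singular locus as small
as possible. Our bases are also orbifolds, namely locally symmetric ones of higher
rank. A congruence condition reduces their singular locus to isolated
points with orbifold group $\Z_2$, and these points are already enough to
kill the fundamental group.

\bigskip

Our aim is to answer both parts of the above question in the negative.

\begin{main}
For every $n\geq 12$ there exist closed simply connected monotone
symplectic manifolds of dimension $2n$ for which $b_2$ and $c_1^n$ are
arbitrarily large. In particular, there are infinitely many homotopy
types of them which contain no complex Fano manifold.
\end{main}

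The examples are resolutions of twistor spaces of orbifolds covered by a
product of hyperbolic 6-spaces. The closest earlier construction is again
due to Fine and Panov (\cite{FP1},\cite{FP2}), who resolved twistor spaces
of hyperbolic 4-orbifolds to obtain simply connected symplectic
6-manifolds with $c_1=0$. In their case the resolution is crepant and can
be taken arbitrarily small. A monotone resolution has a prescribed size,
and so it needs a large neighborhood of the singular set on which the
symplectic form is known. We find such neighborhoods in Section 3.

Once $b_2$ is large, the symplectic forms in Theorem A are not K\"ahler.
This does not yet exclude an unrelated K\"ahler structure on the same
manifold, but with one more hyperbolic factor we can rule that out too.

\begin{main}
For $n\geq 18$ the manifolds in Theorem A can be chosen so that no class
in $H^2(M,\R)$ has the hard Lefschetz property. They are then not homotopy
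equivalent to any compact K\"ahler manifold.
\end{main}

The construction also produces non-trivial finite fundamental groups,
which is again impossible in the complex case. If the dimension is
allowed to grow, there is no restriction on the group.

\begin{main}
Every finite group is the fundamental group of a closed monotone
symplectic manifold.
\end{main}

Finally, observe that our method says nothing about simply connected
manifolds of dimension less than 24. The resolution works in dimension 12
as well, but to control its fundamental group we use Margulis' normal
subgroup theorem, which requires at least two hyperbolic factors.

\section{Preliminaries}

All our orbifolds are quotients of a manifold by a discrete group which
acts properly, preserves the orientation, and has a normal subgroup of
finite index acting freely. Their real cohomology is computed by invariant
forms. Poincar\'e duality and the theorems of Thom and Leray--Hirsch hold
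for it, as one sees by taking invariants in a finite manifold cover.
Cohomology will always have real coefficients.

\medskip

We first recall Lerman's symplectic cut \cite{Le} in the form we need. Let
$S\to E$ be a principal bundle over a closed manifold with group
$S^1=\R/2\pi\Z$ and connection form $\alpha$. Let $\omega_0$ be a closed
2-form on $E$, and assume that $\omega_0+d(h\alpha)$ is symplectic on
$S\times(0,\infty)$, where $h$ is the second coordinate. Equivalently,
$\omega_0+h\,d\alpha$ is symplectic on $E$ for all $h>0$. For an integer
$\nu\geq1$ consider the line bundle
$$
Y_\nu=(S\times\C)/S^1\to E,\qquad s\cdot(u,z)=(s\cdot u,e^{-i\nu s}z).
$$

\begin{lem}\label{cut}
For each $c>0$ there is a symplectic form on $Y_\nu$ which restricts to
$\omega_0+c\,d\alpha$ on the zero section $E$ and is positive on the
fibers, and for which $Y_\nu\setminus E$ is symplectomorphic to
$(S/\Z_\nu)\times(c,\infty)$ with the form $\omega_0+d(h\alpha)$.
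\end{lem}

\begin{proof}
The 1-form
$\lambda=\frac12\left(\nu|z|^2\alpha+\operatorname{Im}(\bar z\,dz)\right)$
is invariant and vanishes on the orbits, so it descends to $Y_\nu$. We
take the form $\omega_0+c\,d\alpha+d\lambda$. Along $E$ it is the direct
sum of $\omega_0+c\,d\alpha$ and the area form of $\C$. Away from $E$ we
can assume that $z$ is real and positive, which determines $u$ up to
$\Z_\nu$. The form then becomes $\omega_0+d(h\alpha)$ with
$h=c+\nu z^2/2$.
\end{proof}

We next introduce the lattices. Fix $r\geq2$, and set
$$
G=\SO_0(6,1)^r,\qquad X=(\Hy^6)^r,
$$
where $\Hy^6$ is real hyperbolic space. For $p\in X$ the geodesic symmetry
$\sigma_p$ belongs to $G$, since 6 is even. We call it the {\it point
reflection} with {\it center} $p$.

Let $\K$ be a totally real number field of degree $r+1$, with ring of
integers $\OO$. Choose $\delta\in\OO$ which is positive in the first $r$
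real embeddings of $\K$ and negative in the last one. The quadratic form
$$
f=x_1^2+\dots+x_6^2-\delta x_7^2
$$
has signature $(6,1)$ in the first $r$ embeddings. It is definite in the
last one, and thus has no non-trivial zero in $\K^7$. We use the first $r$
embeddings to define $\Lambda=\SO(f,\OO)\cap G$, and denote by
$\Lambda(m)$ the subgroup of matrices congruent to the identity modulo
$m\OO$. By \cite{BH}, $\Lambda$ is an irreducible cocompact lattice in
$G$, and by Minkowski's lemma $\Lambda(m)$ is torsion free for every
integer $m\geq3$. We will use the following four theorems, where $\Gamma$
is any subgroup of finite index in $\Lambda$.

\begin{itemize}
\item[$(a)$] Every non-trivial normal subgroup of $\Gamma$ has finite
index. This is Margulis' theorem (\cite{Ma}, Chapter IV), since $G$ has
real rank $r\geq2$, trivial center and no compact factors.
\item[$(b)$] For $q<r$, every class in $H^q(X/\Gamma)$ is represented by
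a $G$-invariant form (\cite{BW}, Chapter VII, \S4).
\item[$(c)$] For fixed $m$ and all but finitely many prime ideals
$\mathfrak l\subset\OO$, the image of $\Lambda(m)$ in
$\SO(f,\OO/\mathfrak l)$ has index at most two. This is strong
approximation for $\Spin(f)$ (\cite{PR}, Theorem 7.12).
\item[$(d)$] For every number field there is an integer $m_0>0$ such that
each unit congruent to $1$ modulo $m_0$ is a square (\cite{Ch}).
\end{itemize}

Theorem A depends only on $(a)$. Concerning $(b)$, notice that the algebra
of $G$-invariant forms on $X$ is generated by the volume forms of the $r$
factors.

\section{Known monotone fibrations}

In this section we review the examples in \cite{Re} and \cite{FP1}, with
the normalizations needed later.

Let $J_0\in\so(2l)\subset\so(2l,1)$ be the standard complex structure of
$\R^{2l}=\C^l$. The twistor space of $\Hy^{2l}$ is the total space of the
fibration
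$$
\SO(2l)/\U(l)\to\SO_0(2l,1)/\U(l)\to\Hy^{2l}.
$$
Set $Q(\xi,\xi')=-\frac12\tr(\xi\xi')$, and decompose
$\so(2l,1)=\fu(l)\oplus\fm\oplus\fp$ orthogonally, where
$\so(2l)=\fu(l)\oplus\fm$ and $\fp=\R^{2l}$. Then $Q$ is positive definite
on $\fm$ and negative definite on $\fp$. With the complex structures
$\frac12\ad J_0$ and $\ad J_0$, these two $\U(l)$-modules are
$\Lambda^2\C^l$ and $\C^l$, respectively.

Let $\theta$ be the left invariant 1-form on $\SO_0(2l,1)$ given by
$Q(J_0,\cdot)$. The 2-form $-d\theta$ descends to an invariant closed form
$\omega$ on the twistor space, and at the base point
$$
\omega(\xi,\xi')=Q([J_0,\xi],\xi'),\qquad\xi,\xi'\in\fm\oplus\fp.
$$
This form is non-degenerate. On $\fp$, this is Weinstein's fatness
condition for $J_0$. In view of the signs of $Q$, an invariant almost
complex structure compatible with $\omega$ is given by
$$
\fm\oplus\fp=\Lambda^2\C^l\oplus\overline{\C^l}.
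$$
The determinant of this representation is $\det^{\,l-2}$. On the other
hand, $i\theta$ restricts on $\fu(l)$ to the differential of $\det$. It
thus defines an invariant connection on the line bundle associated to
$\det$, whose Chern form is $-d\theta/2\pi$. We conclude that
\begin{equation}\label{c1}
2\pi c_1=(l-2)[\omega]
\end{equation}
on every quotient of an open subset of the twistor space by a discrete
subgroup acting freely. For $l=2$ one obtains $c_1=0$, and for $l\geq3$
each torsion free cocompact lattice gives a monotone manifold.

\medskip

From now on we take $l=3$, and consider the product of $r$ copies,
\begin{equation}\label{fib}
F=(\SO(6)/\U(3))^r\to Z=G/\U(3)^r\to X.
\end{equation}
Here $F=(\CP^3)^r$ and $\dim Z=12r$. We equip $Z$ with the sum
$\omega=\omega_1+\dots+\omega_r$ of the symplectic forms of the factors,
and denote by $\omega_F$ its restriction to the fiber over the base point.
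The above argument shows that $2\pi c_1=[\omega]$ on the free quotients of
open subsets of $Z$ as well.

\section{Resolving orbifold fibrations}

We now divide \eqref{fib} by a lattice which contains point reflections.
In order to resolve the quotient, we need to describe $\omega$ far away
from a given fiber. For $p\in X$ define
$$
h_p(x)=\sum_{j=1}^r\left(\cosh\dist(p_j,x_j)-1\right),\qquad x\in X,
$$
and regard $h_p$ also as a function on $Z$. We view a point of $F$ as an
orthogonal complex structure $J=J_1\oplus\dots\oplus J_r$ on $\R^{6r}$.
Global normal forms of the following kind were obtained for Hermitian
symmetric spaces and holomorphic coadjoint orbits in \cite{Mc2} and
\cite{De}. In our case a direct computation suffices.

\begin{lem}\label{normal}
For each $p\in X$ there is a diffeomorphism $Z\cong F\times\R^{6r}$ such
that, in the coordinates $(J,v)$,
$$
\omega=\omega_F-\tfrac12\,d\la Jv,dv\ra,\qquad h_p=\tfrac12|v|^2,\qquad
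\sigma_p(J,v)=(J,-v).
$$
\end{lem}

\begin{proof}
It is enough to consider one factor, and to take for $p$ the point fixed
by $\SO(6)$. Let $a_t=\exp(te_1)$, where $e_1\in\fp=\R^6$. To the point
$ka_t\U(3)$, with $k\in\SO(6)$ and $t\geq0$, we assign
$$
J=kJ_0k^{-1},\qquad v=2\sinh(t/2)\,u,\qquad\text{where } u=ke_1.
$$
By the Cartan decomposition, $(J,tu)$ are global coordinates. Since
$2\sinh(t/2)$ is an odd diffeomorphism of $\R$, so are $(J,v)$. We have
$\frac12|v|^2=\cosh t-1=h_p$, and $\sigma_p$ replaces $k$ by $-k$.

Write $J_0=R_1+R_2+R_3$, where $R_i$ generates the rotations of the plane
spanned by $e_{2i-1},e_{2i}$. Then $a_t$ commutes with $R_2$ and $R_3$,
while the $\so(6)$-component of $\Ad(a_t)R_1$ is $\cosh t\,R_1$. Since
$\theta$ vanishes on $\fp$, its pull back under $(k,t)\mapsto ka_t$ is
$$
Q(\Ad(a_t)J_0,k^{-1}dk)=Q(J_0,k^{-1}dk)+(\cosh t-1)\,Q(R_1,k^{-1}dk).
$$
The differential of the first term on the right is $-\omega_F$. Moreover,
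$Q(R_1,k^{-1}dk)=\la k^{-1}dk\,e_1,e_2\ra=\la Ju,du\ra$, and hence the
second term is $\frac12\la Jv,dv\ra$. This proves the formula for
$\omega=-d\theta$ where $v\neq0$, and by continuity everywhere.
\end{proof}

Set $S=F\times\Sph^{6r-1}$, and let the circle act freely on $S$ by
$s\cdot(J,u)=(J,e^{-sJ}u)$. The quotient $E$ is a bundle over $F$, whose
fiber over $J$ is the projective space $\CP^{3r-1}$ of $(\R^{6r},-J)$. In
particular, $E$ is simply connected. The form $\alpha=-\la Ju,du\ra$ takes
the value 1 on the generator of the action, and it is invariant since $dJ$
and $J\,dJ$ are skew symmetric. So it is a connection form. Writing
$v=\sqrt{2h}\,u$, Lemma \ref{normal} identifies the complement of the
fiber over $p$ with
\begin{equation}\label{polar}
S\times(0,\infty),\qquad\omega=\omega_F+d(h\alpha),\qquad h=h_p.
\end{equation}
Furthermore, $\sigma_p$ acts as the element of order two of the circle. We
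are thus in the situation of Lemma \ref{cut}.

\medskip

Let $\Gamma\subset G$ be a cocompact lattice, and let $P\subset X$ be a
$\Gamma$-invariant subset. We say that $(\Gamma,P)$ is {\it admissible} if
\begin{itemize}
\item[$i)$] each non-trivial element of $\Gamma$ with a fixed point in $X$
is a point reflection with center in $P$;
\item[$ii)$] the convex sets $D_p=\{x\in X:h_p(x)\leq3r\}$, $p\in P$, are
pairwise disjoint.
\end{itemize}
Then $P/\Gamma$ is finite, and the stabilizer of $p\in P$ has order
$\nu_p=1$ or $2$. We denote by $\Gamma^t$ the subgroup generated by the
point reflections in $\Gamma$, which is normal in $\Gamma$. Finally, we
set
$$
c_p=3r-\nu_p,\qquad
M^\circ=\Big(Z\setminus\bigcup_{p\in P}\{h_p\leq c_p\}\Big)/\Gamma.
$$

\begin{prop}\label{resolution}
If $(\Gamma,P)$ is admissible, then $M^\circ$ is an open dense subset of a
closed connected symplectic manifold $(M,\omega)$ of dimension $12r$ with
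the following properties:
\begin{itemize}
\item[$(1)$] $2\pi c_1(M)=[\omega]$;
\item[$(2)$] $\pi_1(M)=\Gamma/\Gamma^t$;
\item[$(3)$] $b_2(M)\geq|P/\Gamma|$ and
$c_1^{6r}[M]\geq\epsilon_r|P/\Gamma|$, where $\epsilon_r>0$ depends only
on $r$.
\end{itemize}
\end{prop}

\begin{proof}
By $i)$, $M^\circ$ is a symplectic manifold. By $ii)$ and \eqref{polar},
it has one end for each $\Gamma$-orbit in $P$, of the form
$$
(S/\Z_{\nu_p})\times(c_p,3r),\qquad\omega=\omega_F+d(h\alpha).
$$
We complete each end by means of Lemma \ref{cut}, with $c=c_p$ and
$\nu=\nu_p$. This gives a closed symplectic manifold $M$, and
$M\setminus M^\circ$ is a disjoint union of copies $E_p$ of $E$, of
codimension two.

To prove $(1)$, recall from Section 2 that $2\pi c_1(M)-[\omega]$ vanishes
on $M^\circ$. By the exact sequence of the pair $(M,M^\circ)$ and the Thom
isomorphism, there are real numbers $b_p$ such that
\begin{equation}\label{diff}
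2\pi c_1(M)-[\omega]=\sum_{p\in P/\Gamma}b_p[E_p].
\end{equation}
We evaluate both sides on a line $\ell_p$ in a fiber $\CP^{3r-1}$ of
$E_p\to F$. Over this fiber $S\to E$ is the Hopf fibration with its
standard connection, and $Y_\nu$ is the $\nu$-th power of the tautological
bundle. Hence
$$
\int_{\ell_p}\omega=c_p\int_{\ell_p}d\alpha=2\pi c_p,\qquad
[E_p]\cdot\ell_p=-\nu_p,
$$
and $\ell_p$ is disjoint from the other $E_q$.

We claim that the symplectic normal bundle of $\CP^{3r-1}$ in $E_p$ is
trivial. Indeed, for all the symplectic forms $\omega_F+h\,d\alpha$,
$h>0$, the normal space is the same, namely the $d\alpha$-orthogonal
complement of the fiber. It projects isomorphically onto $T_JF$. Thus the
forms $\omega_F+h\,d\alpha$, $0\leq h\leq c_p$, are non-degenerate on it,
and give a homotopy to the constant form $\omega_F$ on $T_JF$. It follows
that
$$
c_1(M)\cdot\ell_p=3r-\nu_p=c_p.
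$$
So the left hand side of \eqref{diff} vanishes on $\ell_p$, and $b_p=0$.

For $(2)$, observe that $Z\cong F\times\R^{6r}$ is simply connected. The
sets $\{h_p\leq c_p\}$ form a locally finite family of disjoint tubular
neighborhoods of submanifolds of codimension $6r$. Their complement is
thus connected and simply connected, and $\pi_1(M^\circ)=\Gamma$. A
tubular neighborhood of $E_p$ is simply connected. It meets $M^\circ$ in
a set homotopy equivalent to $S/\Z_{\nu_p}$, whose fundamental group maps
onto the stabilizer of $p$. Now $(2)$ follows from van Kampen's theorem.

Finally, the lines $\ell_p$ show that the classes $[E_p]$ are linearly
independent. By $(1)$, $c_1^{6r}[M]$ is a fixed positive multiple of the
volume of $M$, and the volume of each of the above ends depends only on
$r$ and $\nu_p$. This proves $(3)$.
\end{proof}

\section{Minimizing the fundamental group}

By Proposition \ref{resolution}, we should look for lattices which are
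generated by point reflections, but in which the centers of these
reflections are far apart. We first achieve the second property.

The matrix $\sigma_0=\diag(-1,\dots,-1,1)\in\Lambda$ is a point
reflection. Fix any conjugate $\sigma$ of $\sigma_0$ in $\Lambda$, and set
$$
\Gamma_m=\Lambda(m)\cup\sigma\Lambda(m).
$$
On $X$ we use the distance $\rho(p,q)=\max_j\dist(p_j,q_j)$.

\begin{lem}\label{far}
Let $m\geq14$. Each non-trivial element of $\Gamma_m$ with a fixed point
in $X$ is a point reflection. The centers $p\neq q$ of two such elements
satisfy $4\sinh^2\rho(p,q)\geq m$.
\end{lem}

\begin{proof}
Such an element $\tau$ has finite order. Since $\Lambda(m)$ is torsion
free and contains $\tau^2$, we have $\tau^2=1$ and $\tau\equiv\sigma$
modulo $m$. The trace of $\tau$ is then an integer in $[-7,7]$ congruent
to $-5$ modulo $m$, and hence equal to $-5$. Thus in each factor $\tau$ is
the identity on a line and minus the identity on its orthogonal
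complement. The line is timelike since $\tau$ has a fixed point in
$\Hy^6$. So $\tau$ is a point reflection.

Now let $t_j=\dist(p_j,q_j)$. The product $\sigma_p\sigma_q$ lies in
$\Lambda(m)$, and acts in the $j$-th factor as a transvection of length
$2t_j$. Therefore the number $y=\tr(\sigma_p\sigma_q)-7\in m\OO$ is equal
to $4\sinh^2t_j$ in the $j$-th embedding, $j\leq r$. In particular,
$y\neq0$. In the last embedding $f$ is definite, so that $|y|\leq14$.
Taking the norm of $y$ we get
$$
m^{r+1}\leq14\left(4\sinh^2\rho(p,q)\right)^r,
$$
which proves our claim.
\end{proof}

\begin{prop}\label{lattices}
Given $s\geq1$, the following holds for all sufficiently large $m$. For
every subgroup $\Gamma\subset\Gamma_m$ of finite index with
$\sigma\in\Gamma$, the group $\Gamma/\Gamma^t$ is finite, and there is an
admissible pair $(\Gamma,P)$ with $|P/\Gamma|\geq s$.
\end{prop}

\begin{proof}
The normal subgroup $\Gamma^t$ contains $\sigma$, and hence has finite
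index by Margulis' theorem $(a)$.

Let $\cosh R=3r+1$, so that $D_p$ lies in the closed $\rho$-ball of radius
$R$ around $p$. Let $P_0$ be the set of centers of the point reflections
in $\Gamma_m$. By Lemma \ref{far}, for large $m$ the closed $\rho$-balls
of radius $(3s+1)R$ around the points of $P_0$ are pairwise disjoint.
Choose a geodesic $\gamma$ with $\rho(\gamma(t),\gamma(t'))=|t-t'|$, such
that $\gamma(0)$ is the center of $\sigma$. The stabilizer of $\gamma(0)$
is $\{1,\sigma\}$, and $\sigma\gamma(t)=\gamma(-t)$. Therefore
$$
P=P_0\,\cup\,\Gamma\cdot\{\gamma(3R),\gamma(6R),\dots,\gamma(3sR)\}
$$
has at least $s$ orbits, and its points have mutual distance at least
$3R$. This gives $ii)$, while $i)$ holds by Lemma \ref{far}.
\end{proof}

We apply this to two different choices of $\Gamma$.

\medskip

{\it Trivial fundamental group.}
Take $\Gamma=\Gamma_m^t$. It has finite index in $\Gamma_m$, contains
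$\sigma$, and is generated by its point reflections. By Propositions
\ref{resolution} and \ref{lattices}, we obtain for each $r\geq2$ closed
simply connected monotone manifolds $M$ of dimension $12r$, with $b_2$ and
$c_1^{6r}$ as large as we wish.

For $n\geq12$ take $r=2$ and form the product $M\times\CP^{n-12}$, where
the Fubini--Study form is normalized to represent $2\pi c_1$. It is
monotone and simply connected, and $b_2$ and $c_1^n$ are again unbounded.
Since by \cite{KMM} the second Betti number of a complex Fano manifold is
bounded in terms of its dimension, this proves Theorem A.

\medskip

{\it Finite fundamental groups.}
Take $r=2$, $\sigma=\sigma_0$ and $m$ large. We first show that for each
prime number $\ell$ there is a closed simply connected monotone manifold
$N_\ell$ with a free symplectic action of $\Z_\ell$.

By Dirichlet's theorem on primes, we can choose a prime ideal
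$\mathfrak l$ as in $(c)$ whose residue field has $q\equiv1$ modulo
$4\ell$ elements. The rotations of the plane spanned by $e_1,e_2$ over
this field form a cyclic group of order $q-1$. Among their squares there
is an element $g$ of order $2\ell$. It commutes with $\sigma$, and by
$(c)$ it lies in the image of $\Lambda(m)$. Let
$A\subset\SO(f,\OO/\mathfrak l)$ be the abelian group generated by $g$ and
$\sigma$, and let $\Gamma$ be its preimage in $\Gamma_m$. The composition
of $\Gamma\to A$ with the squaring map of $A$ kills $\Gamma^t$, and its
image has order $\ell$. Thus Propositions \ref{resolution} and
\ref{lattices} give a monotone manifold whose fundamental group is finite
and of order divisible by $\ell$. This group contains an element of order
$\ell$, and we take for $N_\ell$ the universal cover.

Now let $\Pi$ be any non-trivial finite group. For each subgroup
$L\subset\Pi$ of prime order $\ell$, let $L$ act freely on $N_\ell$ as
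above and set
$$
N_L=\{\phi\colon\Pi\to N_\ell\ :\ \phi(ab)=a\phi(b),\ \
\forall\ a\in L,\ b\in\Pi\}.
$$
This is a product of $[\Pi:L]$ copies of $N_\ell$, on which $\Pi$ acts
symplectically by right translations of the argument. If $a\in L$ fixes
$\phi$, then $a\phi(1)=\phi(a)=\phi(1)$, and so $a=1$. Every non-trivial
element of $\Pi$ has a power of prime order, and hence $\Pi$ acts freely
on the product of all the $N_L$. This product is simply connected and
satisfies $2\pi c_1=[\omega]$. The same identity holds on the quotient,
since a finite covering is injective on real cohomology. This proves
Theorem C.

\section{Failure of the Lefschetz property}

We finally prove Theorem B. Let $r=3$ and $\Gamma=\Gamma_m^t$, and let $M$
be one of the simply connected 36-dimensional manifolds obtained in
Section 4. The base $B=X/\Gamma$ has dimension 18. We will find a class in
$H^3(M)$ which is annihilated by the 15-th power of every class of degree
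two. It comes from a totally geodesic cycle in $B$, and we show that this
cycle is non-trivial by the method of Millson and Raghunathan \cite{MR}.
Some care is needed in the choice of $\sigma$, since a point reflection
with center on the cycle reverses its orientation.

We use the hyperboloid model in each factor of $X$, and denote the
bilinear form of $f$ by the same letter. For $w\in\OO^7$ with $f(w)=1$ set
$$
H_w=\{x\in X:f(x_j,w)=0,\ j=1,2,3\}\cong(\Hy^5)^3,
$$
where the $j$-th equation is taken in the $j$-th embedding of $\K$. These
equations give $H_w$ a coorientation. The stabilizer of $e_6$ in $\Gamma$
preserves the coorientation of $H_{e_6}$. It acts cocompactly on
$H_{e_6}$, since it is an arithmetic subgroup of the orthogonal group of
the anisotropic form $f|_{e_6^\perp}$. The quotient thus defines an
oriented 15-cycle $C$ in $B$.

\begin{lem}\label{cycle}
For a suitable choice of $\sigma$, and for infinitely many $m$, the class
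of $C$ in $H_{15}(B,\R)$ is non-zero.
\end{lem}

\begin{proof}
A unit $\varepsilon=a+b\sqrt\delta$, with $a,b\in\OO$ and
$a^2-\delta b^2=1$, defines for each $i\leq6$ an isometry
$\beta_i(\varepsilon)$ of $f$ by
$$
e_i\mapsto ae_i+be_7,\qquad e_7\mapsto\delta be_i+ae_7,
$$
which fixes the other basis vectors. Its square lies in $\Lambda$. The
field $\K(\sqrt\delta)$ has six real places and one complex place. By
Dirichlet's unit theorem, the above units form a group of rank $6-3=3$.

Let $U$ be the span of $e_6,e_7$, and let $T\cong\R^3$ be the flat in $X$
which is the product of the three geodesics determined by $U$. It follows
that the elements $\beta_6(\varepsilon)$ lying in $\Gamma$ contain a
lattice $\Delta$ of translations of $T$. We will show that $C$ has
non-zero intersection number with the torus $T/\Delta$.

Fix one such unit $a+b\sqrt\delta$ of infinite order for which
$\beta_5,\beta_6\in\Lambda$. Then $a,b\neq0$. We choose
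$\sigma=(\beta_5\beta_6)\sigma_0(\beta_5\beta_6)^{-1}$. It fixes the
vector
$$
w_0=\beta_5\beta_6e_7=\delta ab\,e_5+\delta b\,e_6+a^2e_7,\qquad
f(w_0)=-\delta,
$$
and hence $\sigma e_6=-e_6-2bw_0$. So the fifth and seventh coordinates of
$\sigma e_6$ are non-zero. Let $m$ be a multiple of the integer $m_0$ that
$(d)$ associates to $\K(\sqrt\delta)$, so large that neither of these two
coordinates lies in $m\OO$.

The intersection number is the signed count, modulo $\Delta$, of the
intersections of $T$ with the submanifolds $H_w$, $w\in\Gamma e_6$,
provided that they are transversal. Suppose that $H_w$ meets $T$, and
write $w=w'+w''$ with $w'\in U$ and $w''\in U^\perp$. In each of the first
three embeddings $w'$ is orthogonal to a timelike vector. Thus the
algebraic integers $f(w')$ and $f(w'')$ are non-negative in all four
embeddings, and their sum is 1. All conjugates of their product then lie
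in $[0,1/4]$, so that the product vanishes. Since $f$ is anisotropic,
$w\in U$ or $w\in U^\perp$.

On the other hand, $w$ is congruent to $e_6$ or to $\sigma e_6$ modulo
$m$. The second case is now excluded by the choice of $m$. Therefore
$$
w=a'e_6+b'e_7,\qquad a'^2-\delta b'^2=1,\qquad
a'\equiv1,\ \ b'\equiv0\pmod m.
$$
By $(d)$, the unit $a'+b'\sqrt\delta$ is a square. So in each of the first
three embeddings we can write $a'=\cosh t_0$ and
$b'\sqrt\delta=\sinh t_0$. Along the geodesic
$x(t)=\sinh t\,e_6+\delta^{-1/2}\cosh t\,e_7$ we then have
$$
f(x(t),w)=\sinh(t-t_0),
$$
which has a single zero, with positive derivative. Hence all intersections
are transversal and have the same sign. There is at least one, given by
$w=e_6$.
\end{proof}

\begin{prop}\label{lefschetz}
With $\sigma$ and $m$ as in Lemma \ref{cycle}, there is a non-zero class
$x\in H^3(M)$ such that $\kappa^{15}x=0$ for all $\kappa\in H^2(M)$.
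\end{prop}

\begin{proof}
Let $\eta$ be a closed 3-form on $B$ which is Poincar\'e dual to $C$. By
Lemma \ref{cycle} there is a closed 15-form $\eta'$ with
$\int_B\eta\wedge\eta'\neq0$. Using the Poincar\'e lemma, and averaging
over the stabilizers, we can assume that both forms vanish near all the
sets $D_p$. Their pull backs then have compact support in $M^\circ$, and
we regard them as closed forms on $M$. Since
$$
\int_M\omega^9\wedge\eta\wedge\eta'=
\pm\int_F\omega_F^9\cdot\int_B\eta\wedge\eta'\neq0,
$$
the class $x=[\eta]\in H^3(M)$ is non-zero.

Up to homotopy, $M^\circ$ is the complement in $Z/\Gamma$ of finitely many
fibers, which have codimension 18. Thus $H^q(M^\circ)=H^q(Z/\Gamma)$ for
$q\leq3$. The forms $\omega_1,\omega_2,\omega_3$ generate the cohomology
of $F=(\CP^3)^3$, and $H^1(B)=H^2(B)=0$ by $(b)$. So Leray--Hirsch gives
$$
H^2(M^\circ)=\operatorname{span}\{[\omega_1],[\omega_2],[\omega_3]\},
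\qquad H^3(M^\circ)=H^3(B).
$$

Let $\kappa\in H^2(M)$ and $y\in H^3(M)$. On $M^\circ$ they are
represented by a form $\sum t_j\omega_j$, $t_j\in\R$, and by the pull back
of a closed 3-form $\zeta$ on $B$. Let $\Phi$ be the 12-form on $X$
obtained by integrating $(\sum t_j\omega_j)^{15}$ over the fibers of
\eqref{fib}. Since $\eta$ has compact support in $M^\circ$,
$$
\int_M\kappa^{15}xy=
\int_{Z/\Gamma}\Big(\sum t_j\omega_j\Big)^{15}\wedge\eta\wedge\zeta=
\pm\int_B\Phi\wedge\eta\wedge\zeta=\pm\int_C\Phi\wedge\zeta.
$$
But $\Phi$ is $G$-invariant, and hence a linear combination of products of
the volume forms of the factors of $X$. Each of these volume forms
vanishes identically on $H_{e_6}=(\Hy^5)^3$. Thus the integral is zero for
all $y$, and $\kappa^{15}x=0$ by Poincar\'e duality.
\end{proof}

To finish the proof of Theorem B, let $n\geq18$ and consider
$M\times\CP^{n-18}$. A class of degree two has the form $\kappa+\mu$, with
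$\kappa\in H^2(M)$ and $\mu^{n-17}=0$. Every non-zero term in the expansion
of $(\kappa+\mu)^{n-3}$ is divisible by $\kappa^{15}$, and so
$(\kappa+\mu)^{n-3}x=0$. Hence multiplication by $(\kappa+\mu)^{n-3}$ is
never injective on $H^3$, as it would be for a K\"ahler class. Since $m$
can be taken arbitrarily large, so can $b_2$ and $c_1^n$.

\begin{rem*}
For $n>12$ in Theorem A, and for $n>18$ in Theorem B, the projective
factor provides a non-trivial Hamiltonian circle action. So the
conjecture in \cite{FP3} does not extend to high dimensions, even for
simply connected manifolds.
\end{rem*}

\begin{thebibliography}{KMM}

\bibitem[BH]{BH} A.~Borel and Harish-Chandra, {\it Arithmetic subgroups of
algebraic groups}, Ann. of Math. {\bf 75} (1962), 485--535.

\bibitem[BW]{BW} A.~Borel and N.~Wallach, {\it Continuous cohomology,
discrete subgroups, and representations of reductive groups}, second
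edition, Amer. Math. Soc., 2000.

\bibitem[Ch]{Ch} C.~Chevalley, {\it Deux th\'eor\`emes d'arithm\'etique},
J. Math. Soc. Japan {\bf 3} (1951), 36--44.

\bibitem[De]{De} G.~Deltour, {\it On a generalization of a theorem of
McDuff}, J. Diff. Geom. {\bf 93} (2013), 379--400.

\bibitem[FP1]{FP1} J.~Fine and D.~Panov, {\it Hyperbolic geometry and
non-K\"ahler manifolds with trivial canonical bundle}, Geom. Topol.
{\bf 14} (2010), 1723--1763.

\bibitem[FP2]{FP2} J.~Fine and D.~Panov, {\it The diversity of symplectic
Calabi--Yau 6-manifolds}, J. Topol. {\bf 6} (2013), 644--658.

\bibitem[FP3]{FP3} J.~Fine and D.~Panov, {\it Circle-invariant fat bundles
and symplectic Fano 6-manifolds}, J. London Math. Soc. {\bf 91} (2015),
709--730.

\bibitem[FZ]{FZ} L.~Florit and W.~Ziller, {\it Orbifold fibrations of
Eschenburg spaces}, Geom. Dedicata {\bf 127} (2007), 159--175.

\bibitem[KMM]{KMM} J.~Koll\'ar, Y.~Miyaoka and S.~Mori, {\it Rational
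connectedness and boundedness of Fano manifolds}, J. Diff. Geom. {\bf 36}
(1992), 765--779.

\bibitem[Le]{Le} E.~Lerman, {\it Symplectic cuts}, Math. Res. Lett.
{\bf 2} (1995), 247--258.

\bibitem[LP]{LP} N.~Lindsay and D.~Panov, {\it $S^1$-invariant symplectic
hypersurfaces in dimension 6 and the Fano condition}, J. Topol. {\bf 12}
(2019), 221--285.

\bibitem[Ma]{Ma} G.~A.~Margulis, {\it Discrete subgroups of semisimple Lie
groups}, Springer, 1991.

\bibitem[Mc1]{Mc1} D.~McDuff, {\it Examples of simply-connected symplectic
non-K\"ahlerian manifolds}, J. Diff. Geom. {\bf 20} (1984), 267--277.

\bibitem[Mc2]{Mc2} D.~McDuff, {\it The symplectic structure of K\"ahler
manifolds of nonpositive curvature}, J. Diff. Geom. {\bf 28} (1988),
467--475.

\bibitem[MR]{MR} J.~Millson and M.~S.~Raghunathan, {\it Geometric
construction of cohomology for arithmetic groups I}, Proc. Indian Acad.
Sci. Math. Sci. {\bf 90} (1981), 103--123.

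\bibitem[OO]{OO} H.~Ohta and K.~Ono, {\it Notes on symplectic 4-manifolds
with $b_2^+=1$, II}, Internat. J. Math. {\bf 7} (1996), 755--770.

\bibitem[PR]{PR} V.~Platonov and A.~Rapinchuk, {\it Algebraic groups and
number theory}, Academic Press, 1994.

\bibitem[Re]{Re} A.~Reznikov, {\it Symplectic twistor spaces}, Ann. Global
Anal. Geom. {\bf 11} (1993), 109--118.

\bibitem[We]{We} A.~Weinstein, {\it Fat bundles and symplectic manifolds},
Adv. Math. {\bf 37} (1980), 239--250.

\end{thebibliography}

\end{document}
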